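\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sy}{\mathsf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Tzitz\'eica equation in the energy space]{Long-time asymptotics of the Tzitz\'eica equation in the energy space}
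\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior, in the energy norm, of every real finite-energy solution of the Tzitz\'eica equation on the line. No weight, smallness, extra smoothness or spectral condition is imposed. The solution converges to an explicit modulated wave. Its phase is the classical logarithmic phase together with a correction produced by the distant part of the initial data. The correction can be dropped when the energy outside $[-R,R]$ is $o(1/\log R)$, and in general it cannot be dropped when that energy is $O(1/\log R)$. The proof rests on a monotonicity formula for the $3\times3$ spectral problem, which takes the place of self-adjointness.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

At the beginning of the twentieth century Tzitz\'eica \cite{Tz} singled out the surfaces that are now called proper affine spheres. In the indefinite case, and in suitable coordinates, they are governed by the equation
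\begin{equation}\label{Tz}
u_{tt}-u_{xx}=e^{-2u}-e^{u},\qquad u(x,0)=u_0(x),\quad u_t(x,0)=u_1(x).
\end{equation}
Higher conservation laws and symmetries of \eqref{Tz} were found by Dodd and Bullough \cite{DB} and by Zhiber and Shabat \cite{ZS}. Mikhailov \cite{Mi} obtained a $3\times3$ Lax pair by reducing the Toda lattice of period three.

Throughout, $u$ is real. The energy
\[
E=\int_\R\cE\,dx,\qquad \cE=\tfrac12(u_t^2+u_x^2)+W(u),\qquad W(u)=e^u+\tfrac12e^{-2u}-\tfrac32,
\]
is conserved, and $W(u)\ge cu^2$. The nonlinearity is locally Lipschitz on $H^1(\R)$. Hence \eqref{Tz} is globally well posed in $H^1(\R)\times L^2(\R)$, which is exactly the class of finite-energy data.

Logarithmically modified asymptotics for integrable equations go back to Zakharov and Manakov \cite{ZM} and Its \cite{Its}. Their rigorous derivation by nonlinear steepest descent is due to Deift and Zhou \cite{DZ1,DZ2}. For the sine--Gordon equation, the closest $2\times2$ relative of \eqref{Tz}, this was carried out in \cite{CVZ} and, in weighted Sobolev spaces, in \cite{CLL}. Small localized solutions of general Klein--Gordon equations were treated by Delort \cite{De}.

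For \eqref{Tz}, Huang, Wang and Zhu \cite{HWZ} derived pointwise asymptotics for Schwartz data, assuming that there is no discrete spectrum. Tian and Tong \cite{TT} studied complex data with Schwartz tails and finitely many solitons, again under spectral assumptions. Both works use a smooth reflection coefficient whose modulus stays away from one. For finite-energy data the reflection coefficient is only defined almost everywhere, and neither property is available. For the defocusing cubic Schr\"odinger equation with $L^2$ data, X.~Chen \cite{Ch} recently showed that modified scattering to a fixed profile can fail, because the phase remembers remote parts of the datum, and obtained a generalized form of modified scattering.

In this paper we prove an asymptotic formula for all finite-energy solutions of \eqref{Tz}, valid on the whole line in the energy norm. Both its amplitude and its phase are computed from the initial data. We also find the sharp logarithmic decay condition under which the phase reduces to the classical one.

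The main obstacle is that the spectral problem is not self-adjoint. We show that the components of the Jost solution, viewed as points of the complex plane, keep a fixed cyclic order. Invariant cones of this kind are familiar from monotone cyclic feedback systems \cite{MS}. Here they lead to a monotone quantity, which provides all the a priori bounds. Our use of half-line transmission coefficients, outer functions and sum rules follows the theory of Dirac operators with $L^2$ potentials \cite{Den,BD}. The local model is the parabolic cylinder model of \cite{Its,DZ1}, and the last step is a form of testing by wave packets \cite{IT}.

Section \ref{main} states the results. Section \ref{spec} develops the spectral theory and proves Theorem \ref{T1}. Section \ref{long} proves Theorems \ref{T2} and \ref{T3}. The model problem is solved in Appendix \ref{model}.

\section{\bf Main Results}\label{main}

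Vectors in $\CC^3$ are indexed by $j\in\{-1,0,1\}$ modulo $3$, and the dot denotes the bilinear product. Put $\omega=e^{2\pi i/3}$, $\one=(1,1,1)^T$, $(\Sigma\phi)_j=\phi_{j+1}$, $q=\diag(u,0,-u)$ and $B=e^{q/2}\Sigma e^{-q/2}$. Equation \eqref{Tz} is the compatibility condition of
\begin{equation}\label{lax}
\begin{aligned}
\phi_x&=L\phi,& L&=\tfrac12\big(q_t+e^{\beta}B+e^{-\beta}B^T\big),\\
\phi_t&=Z\phi,& Z&=\tfrac12\big(q_x-e^{\beta}B+e^{-\beta}B^T\big).
\end{aligned}
\end{equation}
Let $\Omega(\beta)=x\cosh\beta-t\sinh\beta$ and $\bS=\{|\im\beta|<\pi/3\}$. For data in $C_c^\infty$, let $\psi$ be the solution of \eqref{lax} that equals $e^{\Omega}\one$ to the left of the support of $u$. Let $\chi$ be the solution of the adjoint system $\chi_x=-L^T\chi$, $\chi_t=-Z^T\chi$ that equals $e^{-\Omega}\one$ to the right of the support. Define
\[
a(\beta)=\tfrac13\,\chi\cdot\psi,\qquad a_-(x,t,\beta)=\tfrac13e^{-\Omega}\,\one\cdot\psi,\qquad a_+(x,t,\beta)=\tfrac13e^{\Omega}\,\one\cdot\chi .
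\]
Our first result provides scattering data for every finite-energy solution.

\begin{theorem}\label{T1}
For $\beta\in\bS$, the functions $\psi,\chi$ extend by continuity to all real data in $H^1\times L^2$, and the following hold.
\begin{enumerate}
\item The functions $a,a_\pm$ are holomorphic in $\bS$, positive on $\R$, and of modulus at least $1$. In particular $a$ has no zeros.
\item For almost every $\sigma\in\R$ the nontangential limit
\begin{equation}\label{bdef}
b(\sigma)=\frac1{3\sqrt{a(\sigma)}}\lim_{\beta\to\sigma-i\pi/3}\sum_j\omega^{-j}\psi_j(0,0,\beta)\overline{\chi_j(0,0,\beta)}
\end{equation}
exists. The function $\nu=\frac1{2\pi}\log(1+|b|^2)$ satisfies
\begin{equation}\label{trace}
E=6\sqrt3\int_\R\nu(\sigma)\cosh\sigma\,d\sigma .
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof} See Proposition \ref{jost} and Section \ref{data}.\end{proof}

For $0<\im w<\pi/3$ write $\hat w=w-i\pi/3$ and set
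\[
m_\pm(x,t,w)=\frac{a_\pm(x,t,\hat w)}{a_\pm(x,t,w)^{1/2}},\qquad \nu_\pm(x,t,w)=\frac1\pi\log|m_\pm(x,t,w)| .
\]
Let $\nu_\out(y,w)$ be $\nu_+(y,0,w)$ if $y>0$ and $\nu_-(y,0,w)$ if $y<0$. It depends only on the initial data beyond $y$, and it plays the role of $\nu$ for that part of the data. Inside the light cone write
\[
x=\tau\sinh\theta,\qquad t=\tau\cosh\theta,\qquad \epsilon=(\sqrt3\,\tau)^{-1/2},\qquad k(s)=\frac{3\cosh2s}{\sinh3s},
\]
and define, for large $t$,
\begin{align*}
\Theta_0&=\sqrt3\,\tau+\frac\pi4-\arg b(\theta)-\arg\Gamma\big(1+i\nu(\theta)\big),\\
\cI&=\int_{|\sigma-\theta|>\epsilon}|k(\theta-\sigma)|\,\nu(\sigma)\,d\sigma,\\
\cJ&=\int_{|\sigma-\theta|>\epsilon}|k(\theta-\sigma)|\,\nu_\out\big(x-t\tanh\sigma,\ \sigma+it^{-1/2}\big)\,d\sigma .
\end{align*}
The next theorem is the main result of the paper.

\begin{theorem}\label{T2}
Let $(u_0,u_1)\in H^1(\R)\times L^2(\R)$ be real. Put
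\[
A=2\cdot3^{1/4}\sqrt{\nu(\theta)/\tau},\qquad \Theta=\Theta_0+\cI-2\cJ\qquad\text{for }|x|<t .
\]
Then, as $t\to\infty$,
\begin{equation}\label{asym}
\left\|\begin{pmatrix}u\\u_x\\u_t\end{pmatrix}-1_{|x|<t}\,A\begin{pmatrix}\cos\Theta\\ \sqrt3\sinh\theta\,\sin\Theta\\-\sqrt3\cosh\theta\,\sin\Theta\end{pmatrix}\right\|_{L^2(\R,dx)}\longrightarrow0 .
\end{equation}
\end{theorem}
\begin{proof} See Section \ref{pfT2}.\end{proof}

The third result says when the correction $\cJ$ is needed. Let $\cT(R)=\int_{|x|>R}\cE(x,0)\,dx$.

\begin{theorem}\label{T3}
\begin{enumerate}
\item If $\cT(R)=o(1/\log R)$ as $R\to\infty$, then \eqref{asym} holds with $\Theta=\Theta_0+\cI$.
\item There are smooth finite-energy data with $\cT(R)=O(1/\log R)$ for which \eqref{asym} is false with $\Theta=\Theta_0+\cI$.
\end{enumerate}
\end{theorem}
\begin{proof} See Section \ref{pfT3}.\end{proof}

\begin{remark}
If $\nu$ is H\"older continuous at $\theta$, then $\cI=\nu(\theta)\log\tau+c(\theta)+o(1)$. This is the type of phase found in \cite{HWZ}, where the stationary point is $\lambda_0=e^{-\theta}$. The convergence in \eqref{asym} comes without a rate. We do not recover the pointwise error bounds that \cite{HWZ} gives for Schwartz data.
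\end{remark}

\section{\bf Spectral analysis}\label{spec}

Constants may depend on $E$ and on a bound for $|\re\beta|$, unless we say that they are uniform in $\beta$. A prime on a function of $x$ denotes $\partial_x$.

\subsection{Lax pair}
We have $(B\phi)_j=c_j\phi_{j+1}$ with $c_j=e^{(q_j-q_{j+1})/2}$ and $\prod c_j=1$. Let $\mathcal A=\diag(\omega^j)$ and $(\mathcal B\phi)_j=\phi_{-j}$. Both $X=L$ and $X=Z$ are traceless and satisfy
\begin{equation}\label{sym}
X(\beta)\mathcal A=\mathcal AX(\beta+\tfrac{2\pi i}3),\qquad \mathcal BX(\beta)\mathcal B=-X(\beta+i\pi)^T,\qquad \overline{X(\beta)}=X(\bar\beta).
\end{equation}
Moreover $\overline{\chi(x,t,\beta)}$ is the function $\psi$ of the reflected solution $u(-x,t)$, evaluated at $(-x,t,-\bar\beta)$. Every statement about $\psi$ therefore has a counterpart for $\chi$.

Along light rays, \eqref{lax} becomes a system for $e^{\pm q/2}\phi$ whose coefficients contain no derivative of $u$. Any two points are joined by two null segments. So the transfer matrix of \eqref{lax} between two points is entire in $\beta$ and extends continuously to finite-energy data.

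We use Fourier coordinates $\phi_j=\sy_1+\sy_2\omega^j+\sy_3\omega^{-j}$. In them $L=\diag(\mu_1,\mu_2,\mu_3)+V$, where $\mu_1=\cosh\beta$ and $\mu_{2,3}=\cosh(\beta\pm2\pi i/3)$. The real parts of $\mu_1-\mu_2$ and $\mu_1-\mu_3$ are positive in $\bS$. Since $\sum(c_j-1)=O(u^2)$,
\begin{equation}\label{V}
|V|\le C\sqrt\cE,\qquad V_{ll}=O(u^2).
\end{equation}
At $\beta=\hat w$ one computes
\begin{equation}\label{V21}
\mu_1-\mu_2=-i\sqrt3\sinh w,\qquad V_{21}=\frac{\sqrt3\,u\cosh w+iu_t}{2\sqrt3}+O(u^2).
\end{equation}

\subsection{Direct scattering problem}
We begin with data in $C_c^\infty$.

\begin{lemma}\label{cone}
Let $\beta=\sigma-i\gamma$ with $0<\gamma<\pi/3$. Then
\[
\psi_{j+1}/\psi_j=r_je^{i(\gamma-\gamma_j)},\qquad r_j>0,\quad\gamma_j>0,\quad\textstyle\sum_j\gamma_j=3\gamma .
\]
As $x$ runs over $\R$, the function
\[
F=\frac16\sum_j\log\frac{|\psi_j|^2\sin\gamma_j}{\sin\gamma}-\re\Omega
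\]
is nondecreasing and goes from $0$ to $\log|a(\beta)|$.
\end{lemma}
\begin{proof}
To the left of the support, $r_j=1$ and $\gamma_j=\gamma$. Let
\[
v_j=\im(e^{i\gamma}\psi_j\bar\psi_{j+1})=|\psi_j\psi_{j+1}|\sin\gamma_j .
\]
As long as all $v_j$ are positive, \eqref{lax} gives
\begin{gather*}
2(\log v_j)'=(q_j+q_{j+1})_t+e^\sigma X_j+e^{-\sigma}\tilde X_j,\\
X_j=c_{j+1}r_{j+1}\frac{\sin(\gamma_j+\gamma_{j+1})}{\sin\gamma_j},\qquad
\tilde X_j=\frac{c_{j-1}}{r_{j-1}}\,\frac{\sin(\gamma_{j-1}+\gamma_j)}{\sin\gamma_j}.
\end{gather*}
Since $3\gamma<\pi$, we have $X_j,\tilde X_j>0$. Hence no $v_j$ can reach zero, which proves the first claim.

The triples $(X_j)$ and $(\tilde X_j)$ have the same geometric mean $X$. The addition formulas give
\[
X^3=\prod_j\frac{\sin(\gamma_j+\gamma_{j+1})}{\sin\gamma_j}=8\cos^3\gamma+z\sin3\gamma,\qquad z=\sum_j\cot\gamma_j-3\cot\gamma .
\]
If $s,s'>0$ and $s+s'<\pi$, then $\cot s+\cot s'\ge2\cot\frac{s+s'}2>0$, and the first inequality is strict unless $s=s'$. Therefore $z+3\cot\gamma\ge\cot(\min_j\gamma_j)$, and $z\ge0$ with equality only when all $\gamma_j=\gamma$. Summing over $j$ and using the arithmetic--geometric mean inequality, we get
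\begin{equation}\label{Fx}
F'\ge\frac{e^\sigma}{12}\sum_j(X_j-X)+\frac{\cosh\sigma}2\,(X-2\cos\gamma)\ge0 .
\end{equation}
Finally, $\psi e^{-\Omega}\to a\one$ as $x\to+\infty$.
\end{proof}

Define $f_\pm,g_\pm$ and $Q$ by
\begin{gather*}
\psi_j=e^{\Omega}a_-(1+f_-\omega^j+g_-\omega^{-j}),\qquad \chi_j=e^{-\Omega}a_+(1+f_+\omega^{-j}+g_+\omega^{j}),\\
a=a_-a_+Q,\qquad Q=1+f_-f_++g_-g_+ .
\end{gather*}
By Lemma \ref{cone}, the numbers $\psi_j$ lie in a sector of opening less than $2\pi/3$. Thus
\begin{equation}\label{comp}
\tfrac16\textstyle\sum|\psi_j|\le|a_-e^\Omega|\le\frac13\sum|\psi_j|,\qquad |f_-|,|g_-|\le2 .
\end{equation}
Let $\tilde a=e^{-\Omega}(\prod\psi_j)^{1/3}$. By concavity of $\log\sin$,
\begin{equation}\label{atilde}
0\le F\le\log|\tilde a|,\qquad |a_-|\ge\tfrac12|\tilde a|\ge\tfrac12 .
\end{equation}
By conjugation and continuity, the bounds that do not involve $F$ hold in all of $\bS$. For real $\beta$ the $\psi_j$ are positive.

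\begin{proposition}\label{jost}
The functions $\log a_\pm$, $f_\pm$, $g_\pm$ extend continuously to data in $H^1\times L^2$, uniformly in $x\in\R$ and locally uniformly in $(t,\beta)\in\R\times\bS$. All the statements above remain true. Locally uniformly in $\beta\in\bS$,
\begin{equation}\label{var}
\int_{-\infty}^x|(\log a_-)'|\le C\int_{-\infty}^x\cE .
\end{equation}
Let $\varrho(x,t)=\int e^{-|x-y|/2}\sqrt{\cE(y,t)}\,dy$. If $0<\eta=\im w\le\pi/6$, then
\begin{equation}\label{fg}
|g_\pm(\hat w)|+|f_\pm(w)|+|g_\pm(w)|\le C\varrho,\qquad |f_\pm(\hat w)|\le C\int e^{-\eta|x-y|}\sqrt{\cE(y,t)}\,dy .
\end{equation}
\end{proposition}
\begin{proof}
With $f=f_-$ and $g=g_-$, the $x$-equation reads
\begin{equation}\label{ric}
\begin{aligned}
(\log a_-)'&=V_{11}+V_{12}f+V_{13}g,\\
f'&=-(\mu_1-\mu_2)f+V_{21}+(V_{22}-V_{11})f+V_{23}g-V_{12}f^2-V_{13}fg,
\end{aligned}
\end{equation}
and $g$ satisfies the second equation with $f,g$ and the indices $2,3$ interchanged. Since $f$ and $g$ are bounded, Duhamel's formula and \eqref{V} give \eqref{fg}. Young's inequality then gives \eqref{var}.

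For two solutions, with potentials $V$ and $\tilde V$, the difference $\delta=|f-\tilde f|+|g-\tilde g|$ obeys
\[
\delta(x)\le C\int_{-\infty}^xe^{-c(x-y)}\big(|V-\tilde V|+|V|\delta\big)\,dy .
\]
As $\int_y^x|V|\le C\sqrt{x-y}$, Gronwall's lemma yields $\delta(x)\le C\int_{-\infty}^xe^{-c(x-y)/2}|V-\tilde V|\,dy$. So $f,g$ are Lipschitz functions of the solution with values in $L^2\cap L^\infty$. The same holds for $(\log a_-)'$ with values in $L^1$.

The limit $\psi$ solves the $x$-equation, and $f,g\to0$ as $|x|\to\infty$. The bound $F\ge0$ keeps the $v_j$ positive in the limit, so Lemma \ref{cone} and \eqref{Fx} persist.
\end{proof}

\subsection{Distance from the vacuum}
Let $\beta=\hat w$, where $w=\sigma+i\eta$ and $0<\eta\le\pi/6$, so that $\gamma=\pi/3-\eta$. Put
\[
\mathsf d_-=\sum_j\Big(|\log r_j|+\Big|\log\frac{\gamma_j}\gamma\Big|\Big),\qquad G_-=\min(\mathsf d_-,\mathsf d_-^2).
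\]
Define $\mathsf d_+,G_+$ from $\bar\chi$ in the same way, and let $\cG(x,t,w)=G_-+G_++\varrho^2$.

\begin{lemma}\label{coer}
At $\beta=\hat w$,
\begin{gather}
\big|F-\log|a_-|\big|+|f_-|^2+|f_+|^2+\big|\log|Q|\big|\le C\cG,\label{Gpt}\\
\int_\R\cG(x,t,w)\,dx\le C\eta^{-1}\big(1+\log|a(\hat w)|\big).\label{Gint}
\end{gather}
Moreover, $\arg Q$ is bounded on $\bS$.
\end{lemma}
\begin{proof}
We have
\[
F-\log|a_-|=\frac13\sum_j\log|1+f_-\omega^j+g_-\omega^{-j}|+\frac16\sum_j\log\frac{\sin\gamma_j}{\sin\gamma}.
\]
When $\mathsf d_-$ is small, $f_-$ and $g_-$ are $O(\mathsf d_-)$ and the linear terms cancel in both sums. Otherwise both sums are $O(\mathsf d_-)$. This follows from \eqref{comp} and from the fact that $\sin\gamma_j$ and $\sin(\gamma_j+\gamma_{j+1})$ are at least $\sin\gamma_*$, where $\gamma_*=\min\gamma_j$.

Let $\gamma_j^+$ be the angles of $\bar\chi$. Consecutive products $\psi_j\chi_j$ differ in argument by $\gamma_j^+-\gamma_j$. So these products lie in a sector of opening at most $\pi-\gamma_*$. This holds for all $0<\gamma<\pi/3$ and shows that $\arg Q$ is bounded. It also gives
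\[
3|a|\ge\sin(\gamma_*/2)\,\min_j|\psi_j|\,\max_j|\chi_j|,\qquad\text{so}\qquad e^{-C(1+\mathsf d_-)}\le|Q|\le9 .
\]
Since also $|Q-1|\le C\mathsf d_-\mathsf d_+$, we obtain \eqref{Gpt}.

For \eqref{Gint}, let $\mathsf d_1=\sum|\log(\gamma_j/\gamma)|$. The function $z$ has a nondegenerate minimum at $\gamma_j=\gamma$, has no other zero, and is at least $\cot\gamma_*-3\cot\gamma$. Thus $\min(\mathsf d_1,\mathsf d_1^2)\le C\log(1+z)$. Since $\sin3\gamma=\sin3\eta$, \eqref{Fx} gives
\[
F'\ge c\log(1+\eta z)\ge c\,\eta\log(1+z).
\]
The numbers $\xi_j=\log(X_j/X)$ have sum zero, so \eqref{Fx} also gives $F'\ge c\min(|\xi|,|\xi|^2)$. Finally $\log r_{j+1}=\xi_j+O(|u|+\mathsf d_1)$. Hence $G_-\le C(\eta^{-1}F'+u^2)$. Integrate in $x$, argue likewise for $G_+$, and use $\int\varrho^2\,dx\le C$.
\end{proof}

\subsection{Reduction to a $2\times2$ system}
Let $|\im w|<\pi/3$. By \eqref{sym}, $n=\mathcal A\mathcal B\psi(w)$ solves the adjoint system at $\beta=\hat w$. The solutions $\phi$ of \eqref{lax} at $\hat w$ with $n\cdot\phi=0$ form a plane, given in Fourier coordinates by
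\[
\sy_3=-f_-(w)\,\sy_1-g_-(w)\,\sy_2 .
\]
To such a solution we attach the vector
\[
Y=\big(e^{\Omega(w)}a_-(w)\big)^{-1/2}(\sy_1,\sy_2)^T .
\]
The cross product of two solutions in the plane is a constant multiple of $n$. Hence the determinant of two vectors $Y$ is independent of $(x,t)$.

The map $\phi\mapsto\mathcal A\bar\phi$ takes the plane at $w$ to the plane at $\bar w$, and it takes $Y$ to $Y^*=(\bar Y_2,\bar Y_1)^T$. So the vectors $Y$ at two points $P,P'$ of the $(x,t)$-plane are related by a matrix $T(P,P',w)$, holomorphic in $|\im w|<\pi/3$, with
\begin{equation}\label{Tsym}
\det T=1,\qquad T(\bar w)=\sigma_1\overline{T(w)}\sigma_1,\qquad\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}

Now let $\im w>0$ and $\vartheta=\frac{\sqrt3}2(t\cosh w-x\sinh w)$, so that $\Omega(\hat w)-\frac12\Omega(w)=i\vartheta$. The solution $\psi(\hat w)$ lies in the plane; for $C_c^\infty$ data this is seen at the far left. Call its vector $Y^-$. Define $Y^+$ by requiring $\det(Y,Y^+)=\frac13a(w)^{-1/2}\chi(\hat w)\cdot\phi$ for all $\phi$ in the plane. Explicitly,
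\begin{equation}\label{Ypm}
Y^-=e^{i\vartheta}m_-\binom1{f_-(\hat w)},\qquad
Y^+=\frac{e^{-i\vartheta}m_+}{Q(w)^{1/2}}\binom{g_+(\hat w)g_-(w)-f_+(\hat w)}{1-g_+(\hat w)f_-(w)} .
\end{equation}
The matrix $\Psi=(Y^-,Y^+)$ satisfies
\[
\Psi(P)=T(P,P',w)\Psi(P'),\qquad\det\Psi=\alpha(w):=a(\hat w)\,a(w)^{-1/2}.
\]
For $\im w\le\pi/6$, Proposition \ref{jost} gives $|Y^\pm|\le C|m_\pm e^{\mp i\vartheta}|$ and $\log Q(w)=O(\varrho^2)$, and
\begin{equation}\label{Yplus}
Y^+=e^{-i\vartheta}m_+\big(-f_+(\hat w)+O(\varrho^2),\ 1+O(\varrho^2)\big)^T .
\end{equation}

\subsection{The scattering data and the proof of Theorem \ref{T1}}\label{data}
We use the Herglotz--Fatou theorem in the following form; see \cite{Ga}. A nonnegative harmonic function on $\bS$ is the Poisson integral of a positive measure on $\partial\bS$, plus nonnegative multiples of $\re e^{\pm3\beta/2}$. Almost everywhere, its nontangential limit equals the density of that measure.

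By \eqref{comp} and \eqref{atilde}, the functions $a_\pm,f_\pm,g_\pm$ have nontangential limits almost everywhere. For real $w$, we denote the resulting boundary values of $m_\pm$, $\nu_\pm$, $Y^\pm$ and $\alpha$ by the same letters.

\emph{Step 1: boundary identities.}
On $\im\beta=-\pi/3$ one has $\sum_jv_j=3\sin\frac\pi3\,(|\sy_1|^2-|\sy_2|^2)$. So $F\ge0$ and the arithmetic--geometric mean inequality give
\begin{equation}\label{bdry}
|a_-|^2(1-|f_-|^2)\ge1\qquad\text{a.e. on }\im\beta=-\pi/3 .
\end{equation}
Since $\log|a_-|$ is bounded below, it follows that $|a_-|\ge1$ in $\bS$. Letting $x\to+\infty$ gives $|a|\ge1$. Together with the reflected statement, this proves Theorem \ref{T1}(1).

By \eqref{comp} and the continuity of the transfer matrix, $\log|a_-(x)/a_-(x')|$ is bounded on bounded subsets of $\bS$. So the singular part of the boundary measure of $\log|a_-|$ does not depend on $x$. The mass of the whole measure on a compact set is at most $C\log a_-(x,t,0)$, which tends to $0$ as $x\to-\infty$. Hence there is no singular part, and the boundary values of $|a_-|$ tend to $1$ locally in measure as $x\to-\infty$.

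For real $w$, the quantity $|Y_1^-|^2-|Y_2^-|^2=|m_-|^2(1-|f_-|^2)$ is independent of $x$ by \eqref{Tsym}. Letting $x\to-\infty$ and using \eqref{bdry}, we see that it equals $1$. With the reflected statement, this gives
\begin{equation}\label{nupm}
\nu_\pm(x,t,\sigma)=-\frac1{2\pi}\log\big(1-|f_\pm(x,t,\hat\sigma)|^2\big)\ge0 .
\end{equation}
As $x\to+\infty$ we have $\varrho\to0$, and $|m_+|\to1$, $f_+\to0$ locally in measure. By \eqref{Yplus}, the constant $|Y_2^+|^2-|Y_1^+|^2$ is therefore also $1$.

Taking $\phi=\mathcal A\bar\psi$ in the definition of $Y^+$ shows that $\det(Y^{+*},Y^-)$ is the limit \eqref{bdef}. In summary, for almost every real $w$,
\begin{equation}\label{inv}
\begin{gathered}
\det(Y^-,Y^{-*})=\det(Y^{+*},Y^+)=1,\\
\det(Y^-,Y^+)=\alpha,\qquad\det(Y^{+*},Y^-)=b .
\end{gathered}
\end{equation}
Consequently
\begin{equation}\label{scat}
Y^-=\alpha Y^{+*}+bY^+,\qquad Y^+=\alpha Y^{-*}-\bar bY^-,\qquad|\alpha|^2=1+|b|^2=e^{2\pi\nu}.
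\end{equation}
The boundary measure of $\log|a|$ has no singular part either. Indeed $a=a_-a_+Q$, and $\log|Q|$ is conjugate to a bounded harmonic function.

\emph{Step 2: large real $\beta$.}
For $\beta\ge1$, the positive vector $\psi^\sharp=e^{-q/2}\psi$ solves
\[
\psi^\sharp_x=\tfrac12\big(q_t-q_x+e^\beta\Sigma+e^{-\beta}e^{-q/2}B^Te^{q/2}\big)\psi^\sharp .
\]
Its Fourier coordinates satisfy \eqref{ric}, with $g^\sharp=\overline{f^\sharp}$, $|f^\sharp|\le1$, and a potential $V^\sharp$. Uniformly in $\beta$, we have $|V^\sharp|\le C\sqrt\cE$ and
\[
V^\sharp_{11}=\tfrac13e^{-\beta}W(u),\qquad V^\sharp_{21},\ -V^\sharp_{12}=\frac{i(u_t-u_x)}{2\sqrt3}+O(e^{-\beta}|u|).
\]
Also $\mu_1-\mu_2\sim\frac12(1-\omega)e^\beta$. Duhamel's formula gives $\|f^\sharp\|_2\le Ce^{-\beta}$ and $\|f^\sharp\|_\infty\le Ce^{-\beta/2}$. It then gives $(\mu_1-\mu_2)f^\sharp\to i(u_t-u_x)/(2\sqrt3)$ in $L^2$ as $\beta\to+\infty$.

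Insert this in the first line of \eqref{ric}, and use $\re(1-\omega)^{-1}=\frac12$. For $\beta\le-1$ argue in the same way with $e^{q/2}\psi$. We find that $\log a_\pm$ and $\log a$ are bounded on the real axis by a constant depending only on $E$, and that
\begin{equation}\label{large}
\lim_{\beta\to\pm\infty}e^{|\beta|}\log a(\beta)=\frac13\int_\R\Big(W(u)+\frac12(u_t\mp u_x)^2\Big)dx .
\end{equation}

\emph{Step 3: integral representation.}
By Steps 1 and 2, $\log|a|$ is the Poisson integral of its boundary values. On both lines of $\partial\bS$ these equal $\frac12\log a(\sigma)+\pi\nu(\sigma)$. So on the real axis
\[
\log a=\Pi*\big(\tfrac12\log a+\pi\nu\big),
\]
where $\Pi$ is the positive kernel with Fourier multiplier $1/\cosh(\pi\xi/3)$. Since $\log a$ is bounded, iteration gives $\log a=K*\nu$, where $K$ has multiplier $2\pi/(2\cosh(\pi\xi/3)-1)$. The same argument applies to $a_\pm$. By analytic continuation, for $\beta\in\bS$,
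\begin{equation}\label{rep}
\log a=\int K(\beta-s)\nu(s)\,ds,\quad\log a_\pm=\int K(\beta-s)\nu_\pm(s)\,ds,\quad K(s)=\frac{2\sqrt3\sinh2s}{\sinh3s}.
\end{equation}
Now $e^{|s|}K(s)$ is bounded and tends to $2\sqrt3$ as $|s|\to\infty$. Fatou's lemma and dominated convergence show that the limits \eqref{large} equal $2\sqrt3\int e^{\pm s}\nu(s)\,ds$. Adding them gives \eqref{trace}. This proves Theorem \ref{T1}.\qed

\medskip
We record some consequences. Extend $\nu$ off the axis by $\nu(w)=\frac1\pi\log|\alpha(w)|$. Since $K(s-i\pi/3)-\frac12K(s)=ik(s)$, \eqref{rep} gives
\begin{equation}\label{mrep}
\log m_\pm(w)=i\int k(w-s)\nu_\pm(s)\,ds,
\end{equation}
and likewise for $\alpha$ and $\nu$. So if $\mathsf h$ is $\nu$, $\nu_\pm$, or a sum of such functions, then $\mathsf h(\cdot+i\eta)=\cP_\eta*\mathsf h$ with $\cP_\eta(s)=-\frac1\pi\im k(s+i\eta)$.

We have $k(s)=1/s+O(s)$ near $0$, $k'<0$ on $\R\setminus\{0\}$, and $-k'(s)\sim3e^{-|s|}$ at infinity. Hence there is $\eta_0\in(0,\pi/6)$ such that, for $0<\eta\le\eta_0$,
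\begin{equation}\label{ker}
\cP_\eta(s)\asymp\eta e^{-|s|}\Big(1+\frac1{s^2+\eta^2}\Big),\qquad\int\cP_\eta=1+O(\eta).
\end{equation}
In particular $\mathsf h\ge0$ and $|m_\pm|,|\alpha|\ge1$ for $0<\im w\le\eta_0$. For $0\le\eta\le r\le\eta_0$, uniformly in $\sigma\in\R$,
\begin{equation}\label{har}
\int_{|s-\sigma|\le2r}\mathsf h(s+i\eta)\,ds\le Cr\,\mathsf h(\sigma+ir),\qquad\int_\sigma^{\sigma+1}\mathsf h(s+i\eta)\,ds\le C .
\end{equation}
The second bound uses \eqref{rep} and Step 2. By \eqref{rep} at $\beta=0$ and \eqref{var}, for each $S$,
\begin{equation}\label{tail}
\int_{-S}^{S}\nu_\out(y,\sigma+i\eta)\,d\sigma\le C\,\cT(|y|).
\end{equation}
Finally, Lemma \ref{coer} and \eqref{har} give, for every $t$ and $0<\eta\le\eta_0$,
\begin{equation}\label{add}
|\nu_-+\nu_+-\nu|\le C\cG,\qquad\int_{-S}^S\int_\R\cG(x,t,\sigma+i\eta)\,dx\,d\sigma\le\frac C\eta .
\end{equation}

\section{\bf Long-time asymptotics for the Tzitz\'eica equation}\label{long}

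Call a point $(x,t)$ \emph{$M$-good} if $\int_{x-r}^{x+r}\cE(y,t)\,dy\le Mr/t$ for all $r>0$. By the Hardy--Littlewood inequality, the set of $x$ that are not $M$-good has measure at most $Ct/M$. From now on constants may also depend on $M$. At a good point, \eqref{fg} gives
\begin{equation}\label{good}
\varrho\le Ct^{-1/2},\qquad|f_\pm(\hat w)|\le\frac C{\sqrt t\,\im w}.
\end{equation}
Thus $Q$ is close to $1$ when $\sqrt t\,\im w$ is large, and there is $N_0$ such that
\begin{equation}\label{apri}
\nu_-+\nu_+\le\nu+1\qquad\text{for }N_0t^{-1/2}\le\im w\le\eta_0 .
\end{equation}

Fix $S>0$. A quantity $\mathcal R(N,t,\theta)$ is called \emph{negligible} if, for every $\delta>0$,
\[
\lim_{N\to\infty}\limsup_{t\to\infty}\big|\{|\theta|\le S:|\mathcal R|>\delta\}\big|=0 .
\]
It suffices to check this on the set of $M$-good points, for each fixed $M$. Put
\[
w_N=\theta+iN\epsilon,\qquad\Delta_N=\im\log\frac{m_-}{m_+}(x,t,w_N)+2\nu(\theta)\log N .
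\]

\subsection{Local behavior at the critical point}

\begin{proposition}\label{local}
The quantity $Nf_-(x,t,\hat w_N)-\sqrt{\nu(\theta)}\,e^{-i(\Theta_0+\Delta_N)}$ is negligible.
\end{proposition}
\begin{proof}
Fix $\theta$ at which $m_\pm(0,0,\cdot)$ and $\Psi(0,0,\cdot)$ have nontangential limits and \eqref{inv} holds. Call the limit matrix $\Psi_0$. Let $P_n=(t_n\tanh\theta,t_n)$ be $M$-good points with $t_n\to\infty$. We show that along $P_n$ the upper limit of the modulus of the quantity is at most $C_\theta N^{-2}$, where $C_\theta$ depends only on $\nu(\theta)$. By Fatou's lemma this suffices. We may pass to subsequences freely.

Put $w=\theta+\epsilon_n\zeta$, so that $\vartheta(P_n,w)=\frac{\sqrt3}2\tau_n+\frac14\zeta^2+o(1)$. Let $T_n(\zeta)=T(P_n,(0,0),w)$. Let $\mathsf h_n$ and $\mathsf h_n^0$ be $\pi(\nu_-+\nu_+)$ at $P_n$ and at the origin, as functions of $\zeta$. For $\im\zeta>0$ we have $T_n=\Psi(P_n)\Psi(0,0)^{-1}$ and $|\alpha|\ge1$. So, locally in $\zeta$,
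\[
\log^+\|T_n\|\le C+\mathsf h_n+\mathsf h_n^0 .
\]
By \eqref{apri}, there is $N_1$ such that $\limsup\mathsf h_n(\zeta)\le\pi\nu(\theta)+\pi$ whenever $\im\zeta\ge N_1$. Also $\mathsf h_n^0$ converges at each point. By \eqref{har}, both functions are bounded in $L^1$ of each bounded subset of the upper half-plane.

The function $\log^+\|T_n\|$ is subharmonic, and it is symmetric under $\zeta\mapsto\bar\zeta$ by \eqref{Tsym}. The sub-mean value inequality shows that $T_n$ is locally bounded in $\CC$. So we may assume that $T_n\to T_\infty$, an entire function satisfying \eqref{Tsym}. We may also assume that $\mathsf h_n\to\mathsf h$ in the upper half-plane. There $\Psi(P_n)\to\Psi_\infty:=T_\infty\Psi_0$.

With $\sigma_3=\diag(1,-1)$, we have $\|\Psi_\infty e^{-i\zeta^2\sigma_3/4}\|\le Ce^{\mathsf h}$. The function $\mathsf h$ is bounded for $\im\zeta\ge N_1$. By \eqref{har}, its integrals over unit discs, intersected with the upper half-plane, are uniformly bounded. By \eqref{good} and \eqref{Yplus}, the off-diagonal entries of $\Psi_\infty e^{-i\zeta^2\sigma_3/4}$ tend to $0$ as $\zeta\to i\infty$.

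Let $\Psi_p$ be the model of Appendix \ref{model}, with $|p|^2=\nu(\theta)$. By \eqref{Ainv} we can choose $p$ and unimodular constants $C_\pm$ so that
\[
\Psi_{\rm mod}=\Psi_p\diag(C_-,C_+)
\]
has, for real $\zeta$, the same four determinants \eqref{inv} as $\Psi_0$. These determinants fix the relations \eqref{scat}. Hence $\Psi_{\rm mod}\Psi_0^{-1}$ satisfies \eqref{Tsym}, and so does the entire function $Y_\infty=\Psi_\infty\Psi_{\rm mod}^{-1}$.

In the upper half-plane $\|Y_\infty\|\le Ce^{\mathsf h}$, because $\Psi_pe^{-i\zeta^2\sigma_3/4}$ and its inverse are bounded there. The sub-mean value inequality shows that $Y_\infty$ is bounded on $\CC$, hence constant. Letting $\zeta\to i\infty$ shows that it is diagonal. By \eqref{Tsym} it has the form $e^{i\varphi\sigma_3}$ with $\varphi$ real. Such a factor only changes the arguments of $p$ and $C_\pm$. After renaming these,
\[
\Psi_\infty=\Psi_p\diag(C_-,C_+),\qquad b(\theta)=C_-\bar C_+\,b_p .
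\]

Now evaluate at $\zeta=iN$ and use \eqref{Ypm}, \eqref{Yplus} and \eqref{Aasy}. Up to errors $O(N^{-2})+o(1)$,
\[
Nf_-=-p,\qquad C_-\bar C_+=e^{i(\sqrt3\tau_n+\Delta_N)} .
\]
The formula \eqref{Ainv} for $b_p$ now gives $-p=\sqrt{\nu(\theta)}\,e^{-i(\Theta_0+\Delta_N)}$, up to the same errors.
\end{proof}

\subsection{Transport of the spectral density}
To compute $\Delta_N$ we must know $\nu_\pm$ at time $t$. The next lemma says that $\nu_-(x,t,\sigma+i\eta)$ is almost an increasing function of $x-t\tanh\sigma$.

\begin{lemma}\label{two}
Given a bound for $|\sigma|$, there are $\varrho_0,\ell_0>0$ with the following property. Let $P=(x,t)$ and $P'=(x',t')$ satisfy $\varrho(P),\varrho(P')<\varrho_0$. Let $0<8\eta\le d\le\eta_0$ and $\ell\ge\ell_0$, and suppose that
\[
(x-x')-(t-t')\tanh s\ge\ell/\eta\qquad\text{for }|s-\sigma|\le d .
\]
Then, with $w_1=\sigma+i\eta$ and $w_2=\sigma+id$,
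\[
\nu_-(P',w_1)-\nu_-(P,w_1)\le C\Big(e^{-\ell}+\frac\eta d\,e^{C\nu(w_2)}+\sum_{l=1,2}\big(\cG(P,w_l)+\cG(P',w_l)\big)\Big).
\]
\end{lemma}
\begin{proof}
By Proposition \ref{jost} we may assume that the data are in $C_c^\infty$. Then $Y^\pm$ and $1/\alpha$ are continuous up to $\im w=0$. Put
\begin{gather*}
\Phi=\frac{Y_2^+(P)Y_1^-(P')}\alpha,\qquad\Xi=\frac{Y_1^+(P)Y_2^-(P')}\alpha,\\
H=\frac{Y_1^-Y_2^++Y_2^-Y_1^+}\alpha=1+\frac{2Y_2^-Y_1^+}\alpha .
\end{gather*}
For real $w$, \eqref{scat} gives
\[
\Phi+\bar\Xi=|\alpha|^{-2}\Big(Y_2^+(P)\overline{Y_2^+(P')}+Y_2^-(P)\overline{Y_2^-(P')}\Big).
\]
Taking $P=P'$ shows that $\re H=|\alpha|^{-2}(|Y_2^+|^2+|Y_2^-|^2)$. By Cauchy--Schwarz,
\[
|\Phi+\bar\Xi|\le\tfrac12\re\big(H(P)+H(P')\big)\qquad\text{for real }w .
\]
Let $\delta=\vartheta(P)-\vartheta(P')$. For any constant $\kappa$ with $|\kappa|=1$, the harmonic function
\[
U=\re\Big(\kappa e^{i\delta}\Phi+\bar\kappa e^{-i\delta}\Xi-\tfrac12H(P)-\tfrac12H(P')\Big)
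\]
is therefore nonpositive on the real axis.

By hypothesis, $|e^{-2i\delta}|\le1$ on the rectangle $|\re w-\sigma|\le d$, $0\le\im w\le d$, and $|e^{-2i\delta(w_1)}|\le e^{-\ell}$. So $U\le Ce^{\mathsf h}$ on the rectangle, where $\mathsf h$ is the sum of $\pi(\nu_-+\nu_+)$ at $P$ and at $P'$.

By \eqref{ker}, \eqref{har} and the weak type bound for the maximal function, there are $s_1\in[\sigma-d,\sigma-d/2]$ and $s_2\in[\sigma+d/2,\sigma+d]$ such that $\mathsf h\le C\mathsf h(w_2)$ on the two vertical sides and the top of $[s_1,s_2]\times[0,d]$. Seen from $w_1$, these three sides have harmonic measure at most $C\eta/d$. Hence
\[
U(w_1)\le C\frac\eta d\,e^{C\mathsf h(w_2)} .
\]
By \eqref{Ypm} and \eqref{Yplus}, $|e^{-i\delta}\Xi|\le Ce^{-\ell}|e^{i\delta}\Phi|$ at $w_1$. Choosing $\kappa$ suitably, we get at $w_1$
\[
(1-Ce^{-\ell})\,|e^{i\delta}\Phi|\le\tfrac12|H(P)|+\tfrac12|H(P')|+C\frac\eta d\,e^{C\mathsf h(w_2)} .
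\]
By \eqref{Gpt}, \eqref{Yplus} and \eqref{add},
\begin{gather*}
|H|\le e^{C\cG},\qquad\mathsf h\le2\pi\nu+C\cG(P)+C\cG(P'),\\
\log|e^{i\delta}\Phi|=\pi\nu_-(P')-\pi\nu_-(P)+O(\cG(P)).
\end{gather*}
Take logarithms, and use $\log(e^{s}+\lambda e^{s'})\le s+s'+\lambda$ for $s,s',\lambda\ge0$.
\end{proof}

\subsection{The phase}
In this subsection $P=(x,t)$, $\eta=t^{-1/2}$, $y=x-t\tanh\sigma$ and $w=\sigma+i\eta$.

We first note two bounds for $\nu_\out$. Let $S'\ge S+1$. For fixed $\sigma$ we have $d\theta\le C\,dy/t$ and $|\theta-\sigma|\ge|y|/t$. If $\varphi\ge0$ is nonincreasing, \eqref{tail} gives
\begin{equation}\label{out1}
\int_{-S}^S\int_{-S'}^{S'}\varphi(|\theta-\sigma|)\,\nu_\out(y,w)\,d\sigma\,d\theta\le\frac Ct\int_0^{2t}\varphi(y/t)\,\cT(y)\,dy .
\end{equation}
If $\varphi(s)\le C_N\eta/(s^2+\eta^2)$, the right side tends to $0$ as $t\to\infty$. Next, by \eqref{har}, for any $\varphi\ge0$ that is nonincreasing,
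\begin{equation}\label{out2}
\int_{-S}^S\int_{|\sigma|>S'}\varphi(|\theta-\sigma|)\,\nu_\out(y,w)\,d\sigma\,d\theta\le C\int_{S'-S-1}^\infty\varphi(s)\,ds,
\end{equation}
with $C$ independent of $S'$ and $t$.

\begin{proposition}\label{phase}
The quantity $\Delta_N-\cI+2\cJ$ is negligible.
\end{proposition}
\begin{proof}
Let $h=N\epsilon$ and $R=\sqrt N$. We may restrict $\theta$ to the set $\mathcal H\subset[-S,S]$ on which $P$ is $M$-good and the maximal function of $\nu$ is at most $M$. By \eqref{apri} and \eqref{har}, for $\theta\in\mathcal H$ and large $N$,
\begin{equation}\label{dens}
\int_{|\sigma-\theta|\le r}(\nu+\nu_-+\nu_+)(P,\sigma+i\eta')\,d\sigma\le Cr\qquad(r\ge R\eta,\ \ \eta'\in\{0,\eta\}).
\end{equation}

\emph{Step 1: free transport.} Put $\mu=\nu_--\nu_+$ and $\mu_0=\sgn(y)\,(\nu(w)-2\nu_\out(y,w))$. We claim that, for each $S'$,
\begin{equation}\label{transport}
\limsup_{t\to\infty}\int_{\mathcal H}\int_{|\sigma|\le S',\ |\sigma-\theta|\ge R\eta}\frac{|\mu(P,w)-\mu_0|}{|\sigma-\theta|}\,d\sigma\,d\theta\le\frac CR .
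\end{equation}
By reflection it suffices to treat $y<0$. By \eqref{add},
\[
\mu(P,w)-\mu_0=2\big(\nu_-(P,w)-\nu_-(y,0,w)\big)+O(\cG(P,w)).
\]
Let $d$ be the power of $2$ in $(\eta_0|y|/16t,\ \eta_0|y|/8t]$. Then $d\asymp|\sigma-\theta|$, and $\nu(\sigma+id)\le C$ by \eqref{ker} and the definition of $\mathcal H$. For $|s-\sigma|\le d$ we have $|x-t\tanh s-y|\le|y|/4$.

Apply Lemma \ref{two} to the pairs $\big(P,(3y/2,0)\big)$ and $\big((y/2,0),P\big)$, with $\ell=\eta|y|/4\asymp d/\eta$. This is allowed for large $N$ and $t$, because $|y|\ge cR\sqrt t$ and $\varrho(y,0)\to0$ as $|y|\to\infty$. Up to the errors of that lemma, $\nu_-(P,w)$ lies between $\nu_-(3y/2,0,w)$ and $\nu_-(y/2,0,w)$.

By \eqref{Gpt},
\[
\pi\nu_-(\cdot,0,w)=F(\cdot,0,\hat w)-\tfrac12\log|a_-(\cdot,0,w)|+O(\cG).
\]
Introduce the nondecreasing function
\[
\tilde F(y)=F(y,0,\hat w)+\int_{-\infty}^y|(\log a_-)'(s,0,w)|\,ds .
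\]
We obtain
\begin{equation}\label{sand}
|\mu(P,w)-\mu_0|\le C\Big(\frac\eta d+\sum\cG+\tilde F(y/2)-\tilde F(3y/2)\Big).
\end{equation}
The sum runs over the points $P$, $(y/2,0)$, $(y,0)$, $(3y/2,0)$ and the spectral parameters $\sigma+i\eta$, $\sigma+id$.

Integrate \eqref{sand} against $d\sigma\,d\theta/|\sigma-\theta|$. The first term contributes at most $C/R$. By \eqref{add}, the terms $\cG$ at height $\eta$ contribute at most $C(R\eta)^{-1}t^{-1}\eta^{-1}=C/R$. Those at height $d$ contribute at most $C\sum_{d\ge cR\eta}(td^2)^{-1}\le C/R^2$.

For the remaining terms use $d\theta/|\sigma-\theta|\le C\,dy/|y|$. With $y_0=cR\sqrt t$,
\[
\int_{-\infty}^{-y_0}\big(\tilde F(y/2)-\tilde F(3y/2)\big)\frac{dy}{|y|}\le\tilde F(-y_0/2)\log3 .
\]
The function $\log|\tilde a|$ is harmonic and nonnegative on $\bS$. So \eqref{atilde} and \eqref{var} give
\[
\int_{-S'}^{S'}\tilde F(-y_0/2)\,d\sigma\le C\log\tilde a(-y_0/2,0,0)+C\,\cT(y_0/2)\longrightarrow0 .
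\]
This proves \eqref{transport}.

\emph{Step 2: the kernel.} By \eqref{mrep},
\[
\Delta_N-2\nu(\theta)\log N=\int\kappa(\theta-\sigma)\,\mu(P,\sigma)\,d\sigma,\qquad\kappa(s)=\re k(s+ih).
\]
The kernel $\kappa$ is odd, and $|\kappa^{(l)}(s)|\le Ce^{-|s|/2}(|s|+h)^{-1-l}$ for $l=0,1$. The Lipschitz function $\kappa_*=\kappa\sgn$ obeys the same bounds. Use \eqref{ker}, and split the convolution at distance $(|s|+h)/2$ from $s$. This gives
\[
|\cP_\eta*\kappa-\kappa|+|\cP_\eta*\kappa_*-\kappa_*|\le C\eta^{1/2}(|s|+h)^{-3/2}.
\]
By \eqref{dens}, replacing $\mu(P,\sigma)$ by $\mu(P,w)$ therefore costs $O(N^{-1/2})$.

Next replace $\mu(P,w)$ by $\mu_0$. On $|\sigma-\theta|\le R\eta$, the terms $\mu(P,w)$ and $\nu(w)$ contribute $O(R\eta/h)=O(N^{-1/2})$ by \eqref{dens}, and the term $\nu_\out$ is negligible by \eqref{out1}. The rest of $|\sigma|\le S'$ is covered by \eqref{transport}. The region $|\sigma|>S'$ contributes $O(e^{-S'/2})$ in $L^1(d\theta)$, uniformly in $N$ and $t$, by \eqref{har} and \eqref{out2}. Since $S'$ is arbitrary, the replacement is negligible.

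Now $\sgn y=\sgn(\theta-\sigma)$. Undoing the smoothing of $\nu$ costs another $O(N^{-1/2})$. So, up to negligible terms,
\[
\Delta_N-2\nu(\theta)\log N=\int\kappa_*(\theta-\sigma)\big(\nu(\sigma)-2\nu_\out(y,w)\big)\,d\sigma .
\]
Finally,
\begin{gather*}
\kappa_*(s)-|k(s)|1_{|s|>\epsilon}=\frac1\epsilon\,\varphi_N\Big(\frac s\epsilon\Big)+O\Big(\frac h{1+s^2}\Big),\\
\varphi_N(s)=\frac{|s|}{s^2+N^2}-\frac{1_{|s|>1}}{|s|},\qquad\int_\R\varphi_N=-2\log N .
\end{gather*}
Here $|\varphi_N(s)|\le C_N/(1+s^2)$. At Lebesgue points of $\nu$, the integral of this difference against $\nu$ tends to $-2\nu(\theta)\log N$ as $t\to\infty$. Its integral against $\nu_\out$ tends to $0$ in $L^1(d\theta)$, by \eqref{out1} and \eqref{out2}. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}\label{pfT2}
Let
\[
\mathbf u=\big(\sgn(u)\sqrt{2W(u)},\ u_x,\ u_t\big),\qquad\mathbf e=\frac{(1,\ i\sinh\theta,\ -i\cosh\theta)}{\sqrt2\cosh\theta}.
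\]
Then $\|\mathbf u\|_2^2=2E$, $|\mathbf e|=1$ and $\mathbf e\cdot\mathbf e=-\tanh^2\theta$. Put
\[
\fp_*=1_{|x|<t}\,3\sqrt2\,\epsilon\cosh\theta\,\sqrt{\nu(\theta)}\,e^{-i\Theta}.
\]
Then $2\re(\fp_*\mathbf e)$ is the profile in \eqref{asym}, with its first component multiplied by $\sqrt3$. Moreover $|\fp_*|^2dx=6\sqrt3\,\nu(\theta)\cosh\theta\,d\theta$, so $\|\fp_*\|_2^2=E$ by \eqref{trace}.

\emph{Step 1: an averaging operator.} In Steps 1 and 2, the functions $\theta$, $\epsilon$ and $\mathbf e$ of $x$ are continued as constants outside $|x|\le t\tanh S$. Put
\[
\xi=\sqrt3\sinh\theta,\qquad\Lambda=\sqrt3N\epsilon\cosh\theta\asymp Nt^{-1/2},\qquad\fq=\bar{\mathbf e}\cdot\mathbf u .
\]
The derivatives of $\xi$, $\mathbf e$ and $\log\Lambda$ are $O(1/t)$. Let $\fp\in L^2$ solve
\[
\fp'=(i\xi-\Lambda)\fp+\Lambda\fq .
\]
Young's inequality gives $\|\fp\|_2\le C$. We have
\[
(|\fp|^2)'=2\Lambda\big(\re\bar\fp\fq-|\fp|^2\big),\qquad(\fp^2)'=2i\xi\fp^2+2\Lambda\fp(\fq-\fp).
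\]
Multiply the first identity by $1/\Lambda$ and the second by the bounded function $\tanh^2\theta/\xi$, and integrate by parts. For fixed $N$ this gives $\re\int\bar\fp\fq=\|\fp\|_2^2+o(1)$ and $\int\fp^2\tanh^2\theta=o(1)$. Hence
\begin{equation}\label{pyth}
\|\mathbf u-2\re(\fp\,\mathbf e)\|_2^2=2E-2\|\fp\|_2^2+o(1).
\end{equation}

\emph{Step 2: the value of $\fp$ at a good point.} Let $(x,t)$ be $M$-good with $|\theta|\le S$. In Duhamel's formula for $\fp(x)$, freeze the coefficients at $x$. The exponent changes by $O((x-y)^2/t)$, so the error is $t^{-1/2}(O(N^{-2})+o(1))$.

Replace the first component of $\mathbf u$ by $\sqrt3u$, and integrate by parts to replace $u_x$ by $i\xi u$. These changes cost $O(N/t)$. They turn $\fq$ into $(\sqrt3u\cosh\theta+iu_t)/\sqrt2$. By \eqref{V21} we obtain, at $\beta=\hat w_N$,
\[
\fp(x)=\sqrt6\,\Lambda\int_{-\infty}^xe^{-(\mu_1-\mu_2)(x-y)}V_{21}(y)\,dy+t^{-1/2}\big(O(N^{-2})+o(1)\big).
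\]
Compare this with Duhamel's formula for $f_-$ in \eqref{ric}. The terms containing $g_-$ or $V_{ll}$ contribute $O(t^{-1/2})$ to $f_-(x)$, by \eqref{V}, \eqref{fg} and Young's inequality. By \eqref{fg} and Cauchy--Schwarz,
\[
|f_-(y)|^2\le CN^{-2}\big(1+\Lambda|x-y|\big).
\]
So the term $V_{12}f_-^2$ contributes $O(N^{-3})$. Therefore
\[
\fp(x)=3\sqrt2\,\epsilon\cosh\theta\;Nf_-(x,t,\hat w_N)+t^{-1/2}\big(O(N^{-2})+o(1)\big).
\]
By Propositions \ref{local} and \ref{phase}, $\sqrt t\,(\fp-\fp_*)$ is negligible.

\emph{Step 3: conclusion.} Let $0<\delta<1$. Choose $S$ so that the part $|\theta|>S$ of the integral in \eqref{trace} contributes less than $\delta$. By Step 2 and the integrability of $\nu$, we can fix $N$ with the following property. For all large $t$ there is a set $I_t\subset\{|x|\le t\tanh S\}$ such that
\[
\|\fp-\fp_*\|_{L^2(I_t)}\le\delta,\qquad\|\fp_*\|^2_{L^2(\R\setminus I_t)}\le2\delta .
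\]
Then $\|\fp\|_{L^2(I_t)}^2\ge E-C\delta$, with $C$ depending only on $E$. The left side of \eqref{pyth} is nonnegative. So both it and $\|\fp\|^2_{L^2(\R\setminus I_t)}$ are at most $C\delta+o(1)$. As $\delta$ is arbitrary, $\|\mathbf u-2\re(\fp_*\mathbf e)\|_2\to0$.

Since $\nu\cosh\theta$ is integrable, $\sup_x\int_x^{x+1}|\fp_*|^2\to0$. Hence $\sup_x\int_x^{x+1}\cE\to0$, and so $\|u(t)\|_\infty\to0$. The first component of $\mathbf u$ is $\sqrt3u+O(u^2)$, and \eqref{asym} follows.\qed

\subsection{Proof of Theorem \ref{T3}}\label{pfT3}
The squared $L^2$ distance between the profiles with and without $\cJ$ is comparable to
\begin{equation}\label{dist}
\int_\R\nu(\theta)\,|e^{2i\cJ}-1|^2\,\Upsilon\,d\theta
\end{equation}
for some function $\Upsilon(\theta,t)$ with $1/\cosh\theta\le\Upsilon\le\cosh\theta$. By \eqref{out2}, the part $|\sigma|>S'$ of $\cJ$ is $O(e^{-S'})$ in $L^1(-S,S)$, uniformly in $t$. By \eqref{out1}, the remaining part has $L^1(-S,S)$ norm at most
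\[
C\int_0^{2t}\frac{\cT(y)}{y+\sqrt t}\,dy\le\frac C{\sqrt t}\int_0^{\sqrt t}\cT(y)\,dy+C\,\cT(\sqrt t)\log t .
\]
If $\cT(R)=o(1/\log R)$, then $\cJ\to0$ locally in measure. By \eqref{trace} and dominated convergence, \eqref{dist} tends to $0$. This proves (1).

For (2), fix a real nonzero $\varphi\in C_c^\infty(-1,1)$, and put
\[
\Phi_0(\sigma)=\frac1{24\pi}\Big|\int e^{-i\sqrt3x\sinh\sigma}\varphi(x)\,dx\Big|^2 .
\]
Take $u_0=0$ and $u_1=\sum_n\delta_n\varphi(x-R_n)$, where $\delta_n^2=1/\log R_n$, $R_1\ge8$ and $R_{n+1}\ge R_n^4$. Then $\cT(R)=O(1/\log R)$. Also $\nu_\out(y,\cdot)=0$ for $y<0$.

Suppose for a moment that only the $n$-th bump is present and that $y$ lies to its left. Then $V=\frac12q_t$ does not depend on $\beta$, and $\|V\|_1=O(\delta_n)$. So \eqref{ric} and \eqref{nupm} give $\nu_+(y,0,\sigma)=\delta_n^2\Phi_0(\sigma)+O(\delta_n^3)$, uniformly in $\sigma\in\R$.

Let $t_n=R_n/4$. By Proposition \ref{jost}, we can choose $R_{n+1}$ inductively so large that the later bumps change $\nu_+(y,0,\sigma+it_n^{-1/2})$ by at most $\delta_n^3$ for $|\sigma|\le n$. For bounded $\theta,\sigma$ with $\sigma<\theta-\epsilon$ and large $n$, the point $y=t_n(\tanh\theta-\tanh\sigma)$ lies between bumps $n-1$ and $n$. Hence
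\[
\nu_\out(y,\sigma+it_n^{-1/2})=\delta_n^2\big(\Phi_0(\sigma)+o(1)\big).
\]
Since $\delta_n^2\log(1/\epsilon)\to\frac12$, it follows that $2\cJ\to\Phi_0(\theta)$ locally in measure along $t_n$.

The function $\Phi_0$ is real analytic and nonconstant, so $e^{i\Phi_0}\ne1$ almost everywhere. By \eqref{trace}, $\nu>0$ on a set of positive measure. Thus \eqref{dist} does not tend to $0$ along $t_n$. In view of Theorem \ref{T2}, this proves (2).\qed

\appendix
\section{\bf The model problem}\label{model}

We use the following properties of the parabolic cylinder function $D_s$; see \cite[Chapter 12]{DLMF}. It is entire, and
\[
D_s'+\tfrac z2D_s=sD_{s-1},\qquad D_s'-\tfrac z2D_s=-D_{s+1},\qquad D_s(0)=\frac{2^{s/2}\sqrt\pi}{\Gamma(\frac{1-s}2)} .
\]
As $z\to\infty$ in a closed subsector of $|\arg z|<3\pi/4$, $D_s(z)=z^se^{-z^2/4}(1+O(z^{-2}))$. Near the rays $\arg z=\pm3\pi/4$ there is an additional term of size $O(z^{-s-1}e^{z^2/4})$.

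For $p\in\CC$ and $\nu=|p|^2$, define $\Psi_p=(Y_p^-,Y_p^+)$ by
\begin{align*}
Y_p^-&=e^{\pi\nu/4}\binom{D_{-i\nu}(e^{-i\pi/4}\zeta)}{p\,e^{-3\pi i/4}D_{-i\nu-1}(e^{-i\pi/4}\zeta)},\\
Y_p^+&=e^{\pi\nu/4}\binom{\bar p\,e^{-i\pi/4}D_{i\nu-1}(e^{-3\pi i/4}\zeta)}{D_{i\nu}(e^{-3\pi i/4}\zeta)} .
\end{align*}
By the recurrences, both columns solve
\[
\frac{dY}{d\zeta}=\begin{pmatrix}i\zeta/2&\bar p\\p&-i\zeta/2\end{pmatrix}Y .
\]
For real $\zeta$, so do $Y_p^{-*}$ and $Y_p^{+*}$. The matrix $\Psi_pe^{-i\zeta^2\sigma_3/4}$ is bounded for $\im\zeta\ge0$. As $\zeta\to\infty$,
\begin{equation}\label{Aasy}
\begin{aligned}
Y_p^-&=e^{i\zeta^2/4}\zeta^{-i\nu}\Big(1+O(\zeta^{-2}),\ \frac p{i\zeta}+O(\zeta^{-3})\Big)^T,&&0\le\arg\zeta\le\tfrac\pi2,\\
Y_p^+&=e^{-i\zeta^2/4}(-\zeta)^{i\nu}\big(O(\zeta^{-1}),\ 1+O(\zeta^{-2})\big)^T,&&\tfrac\pi2\le\arg\zeta\le\pi .
\end{aligned}
\end{equation}
The determinant of two solutions is constant. Evaluate the four determinants in \eqref{inv} at $\zeta=+\infty$, $-\infty$, $i\infty$ and $0$, respectively. For the last one use $D_s(0)D_{s-1}(0)=\sqrt{\pi/2}/\Gamma(1-s)$. The first two equal $1$, and the other two are
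\begin{equation}\label{Ainv}
\alpha_p=e^{\pi\nu},\qquad b_p=-\frac{\sqrt{2\pi}\,e^{i\pi/4}e^{\pi\nu/2}}{\Gamma(1+i\nu)}\,p,\qquad|b_p|^2=e^{2\pi\nu}-1 .
\end{equation}
Multiplying the columns by unimodular constants $C_-$ and $C_+$ multiplies $\alpha_p$ by $C_-C_+$ and $b_p$ by $C_-\bar C_+$. Finally, $e^{i\varphi\sigma_3}\Psi_p=\Psi_{pe^{-2i\varphi}}\,e^{i\varphi\sigma_3}$ for real $\varphi$.

\begin{thebibliography}{99}
\bibitem{BD} R. V. Bessonov and S. A. Denisov, \emph{Sobolev norms of $L^2$-solutions to NLS}, arXiv:2211.07051.
\bibitem{CLL} G. Chen, J. Liu and B. Lu, \emph{Long-time asymptotics and stability for the sine-Gordon equation}, arXiv:2009.04260.
\bibitem{Ch} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.
\bibitem{CVZ} P.-J. Cheng, S. Venakides and X. Zhou, \emph{Long-time asymptotics for the pure radiation solution of the sine-Gordon equation}, Comm. Partial Differential Equations 24 (1999), 1195--1262.
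\bibitem{DZ1} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993), 295--368.
\bibitem{DZ2} P. Deift and X. Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. 56 (2003), 1029--1077.
\bibitem{De} J.-M. Delort, \emph{Existence globale et comportement asymptotique pour l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 1--61; erratum, 39 (2006), 335--345.
\bibitem{Den} S. A. Denisov, \emph{Continuous analogs of polynomials orthogonal on the unit circle. Krein systems}, arXiv:0908.4049.
\bibitem{DB} R. K. Dodd and R. K. Bullough, \emph{Polynomial conserved densities for the sine-Gordon equations}, Proc. Roy. Soc. London A 352 (1977), 481--503.
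\bibitem{Ga} J. B. Garnett, \emph{Bounded Analytic Functions}, Springer, 2007.
\bibitem{HWZ} L. Huang, D.-S. Wang and X. Zhu, \emph{Long-time asymptotics of the Tzitz\'eica equation on the line}, Math. Ann. 395 (2026), 18; arXiv:2404.04999.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015), 2661--2675.
\bibitem{Its} A. R. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. 24 (1981), 452--456.
\bibitem{MS} J. Mallet-Paret and H. L. Smith, \emph{The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems}, J. Dynam. Differential Equations 2 (1990), 367--421.
\bibitem{Mi} A. V. Mikhailov, \emph{The reduction problem and the inverse scattering method}, Physica D 3 (1981), 73--117.
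\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\bibitem{TT} S.-F. Tian and J.-F. Tong, \emph{On the Cauchy problem for the Tzitz\'eica equation: Soliton resolution conjecture and asymptotic analysis}, arXiv:2609.30858.
\bibitem{Tz} G. Tzitz\'eica, \emph{Sur une nouvelle classe de surfaces}, C. R. Acad. Sci. Paris 144 (1907), 1257--1259.
\bibitem{ZM} V. E. Zakharov and S. V. Manakov, \emph{Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method}, Soviet Phys. JETP 44 (1976), 106--112.
\bibitem{ZS} A. V. Zhiber and A. B. Shabat, \emph{Klein--Gordon equations with a nontrivial group}, Soviet Phys. Dokl. 24 (1979), 607--609.
\end{thebibliography}

\end{document}
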